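\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Absence of traps in quantum control landscapes for almost every target}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fidelity of a finite-dimensional closed quantum system as a function of the control. It has been conjectured that, generically, all its local maxima are global. The obstruction is the presence of singular controls. We prove the conjecture for every controllable system, every final time and almost every target. We also prove it for the transfer between any two distinct states and almost every Hamiltonian, and we show that it fails for the identity gate on an open set of Hamiltonians. Two steps of the proof adapt a volume argument from optimal transport.
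\end{abstract}

\section*{Introduction}

Let $N\geq 2$, $G=SU(N)$ and $\g=\mathfrak{su}(N)$. A closed quantum system with $N$ levels, driven by $m\geq 1$ external fields during a time $T>0$, obeys the Schr\"odinger equation
\begin{equation}\label{ODE}
\dot U(t)=\Bigl(A_0+\sum_{i=1}^m u_i(t)A_i\Bigr)U(t),\qquad U(0)=I.
\end{equation}
Here $A_j=-\mathrm{i}H_j\in\g$, and taking the Hamiltonians $H_j$ traceless only changes a global phase. The system is called \emph{controllable} if $A_0,\dots,A_m$ generate the Lie algebra $\g$. This is the case for almost every $(A_0,\dots,A_m)\in\g^{m+1}$ (see \cite{Alt02}).

The controls $u$ range over a separable Banach space $\U$ which is continuously and densely embedded in $L^1([0,T],\R^m)$. The usual choice is $L^2$, but $L^p$ with $p<\infty$, $C^k$ and $H^k$ are also allowed. The End-point mapping is
$$E:\U\rightarrow G,\qquad E(u)=U(T).$$
A control is \emph{regular} if the differential of $E$ at this control is onto, and \emph{singular} otherwise.

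Given a smooth function $F:G\rightarrow\R$ and a target $W\in G$, one wants to maximize the function
$$J_W(u):=F\bigl(W^{-1}E(u)\bigr),$$
called the \emph{control landscape}. The two standard objectives are
\begin{subequations}
\begin{gather}
F(V)=\frac{1}{N^2}\,|\tr V|^2,\label{gate}\\
F(V)=\tr(V\rho V^*O),\qquad \rho,\ O\ \text{Hermitian}.\label{obs}
\end{gather}
\end{subequations}
In the first case $J_W$ is the fidelity with respect to the gate $W$. In the second case it is the final expectation of the observable $WOW^*$ for the initial state $\rho$. When $\rho$ and $O$ are the projectors onto unit vectors $\psi_0$ and $\psi_1$, this is the probability of transition from $\psi_0$ to $W\psi_1$. We call \emph{trap} a local maximizer $u\in\U$ of $J_W$, strict or not, such that $J_W(u)<\max_G F$. Every local maximizer which is not global is a trap.\\

In 2004, Rabitz, Hsieh and Rosenthal \cite{RHR04} proposed to explain the success of local optimization in quantum control by the absence of traps. The functions (\ref{gate}) and (\ref{obs}) have only global maxima on $G$, and $E$ is open at a regular control, so a regular control is never a trap. We refer to \cite{CR07} for a survey of this theory. Singular controls escape the argument. Pechen and Tannor \cite{PT11} found singular controls which are traps to second order, and de Fouquieres and Schirmer \cite{FS13} found true traps for particular systems and targets. On the other hand, the numerical study \cite{WLDHR12} found no trap among the singular controls it computed. The conjecture has thus become that \emph{traps are absent for almost every control problem}.

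For $N=2$ and $T$ large enough, the absence of traps was proved by Pechen and Il'in \cite{PI12,PI14}. For arbitrary $N$, Russell, Rabitz and Wu \cite{RRW17} stated that there is no trap for Hamiltonians outside a null set. Their argument, based on parametric transversality, was contested by Zhdanov \cite{Zhd18}, and to our knowledge the conjecture has remained open for $N\geq 3$. One might hope to discard the singular controls by a Sard theorem for End-point mappings. No general theorem of this kind holds: the sub-Riemannian Sard conjecture has been disproved by Lerario, Rizzi and Tiberio \cite{LRT26} (see also Wang and Zelenko \cite{WZ26}).\\

Our main result establishes the conjecture without any genericity assumption on the system.

\begin{thm}\label{T1}
Assume that (\ref{ODE}) is controllable, and let $T>0$ and $F:G\rightarrow\R$ be smooth. There is a set $\mathcal{Z}\subset G$, which is a countable union of compact sets of Haar measure zero, with the following property. If $W\notin\mathcal{Z}$ and $u$ is a local maximizer of $J_W$ in $\U$, then $W^{-1}E(u)$ is a critical point of $F$ with negative semidefinite Hessian.

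In particular, for the objectives (\ref{gate}) and (\ref{obs}), the landscape $J_W$ has no trap for almost every $W\in G$.
\end{thm}

One may instead fix the target and choose the system at random, as in \cite{RRW17}. The answer then depends on the target.

\begin{thm}\label{T2}
Let $T>0$ and let $\psi_0,\psi_1\in\mathbb{C}^N$ be linearly independent unit vectors. For almost every $(A_0,\dots,A_m)\in\g^{m+1}$, the transition probability $|\psi_1^*E(u)\psi_0|^2$ equals $1$ at each of its local maximizers $u\in\U$.
\end{thm}

\begin{thm}\label{T3}
Let $N=3$, $m=1$, $T>0$, and assume that $\U$ contains the constant controls. There is a nonempty open set $\mathcal{O}\subset\g\times\g$ such that, for every $(A_0,A_1)\in\mathcal{O}$, the gate fidelity $J_I$ has a local maximizer at which $J_I<1/2$. For almost every system in $\mathcal{O}$, one has $\sup J_I=1$.
\end{thm}

No lower bound on $T$ is needed in Theorems \ref{T1} and \ref{T2}. When $T$ is too short for the largest possible fidelity to be reached, they say that generically there is no local maximizer at all. They do not assert that gradient methods converge, since an ascending sequence of controls may be unbounded. We also leave open whether Theorem \ref{T2} has an analogue for a fixed gate which is not a multiple of $I$.\\

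Two steps of the proof adapt a volume argument used in Badreddine's work \cite{Bad19} on the Monge problem for sub-Riemannian structures of rank two in dimension four, where singular curves are also the obstruction. There, the points attached to singular geodesics are pushed along a flow which loses almost no volume. Following Cavalletti and Huesmann \cite{CH15}, optimality makes the images disjoint, while their volumes force them to overlap. We encode the traps by countably many Kantorovich potentials and treat the trapped targets in the same way. In \cite{Bad19} the flow is that of a vector field generating the singular curves, and we have no such field here. We use instead the translations of $G$ in the directions annihilated by the singular covector, which preserve volume exactly, and we push the set along a closed polygon rather than along a single arc.\\

Section \ref{strategy} introduces the potentials and states two propositions, which are proved in Sections \ref{S2} and \ref{S3}. Theorem \ref{T1} is deduced from them in Section \ref{S4}. Sections \ref{S5} and \ref{S6} contain the proofs of Theorems \ref{T2} and \ref{T3}.

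\section{Strategy of proof}\label{strategy}

We denote by $\vol$ the Haar measure of $G$ and by $|\cdot|$ the Frobenius norm. The second assertion of Theorem \ref{T1} follows from the first one and from the next lemma. It is well known (see \cite{Bro91,CR07,FS13}), and we include a proof in Appendix \ref{A}.

\begin{lem}\label{kin}
Let $F$ be given by (\ref{gate}) or (\ref{obs}). Every critical point of $F$ with negative semidefinite Hessian is a global maximizer of $F$.
\end{lem}

Fix a smooth function $\Phi:G\times G\rightarrow\R$. For Theorem \ref{T1} it will be $\Phi(W,U)=F(W^{-1}U)$. The following objects are borrowed from optimal transport (see \cite{Vil08}).

\begin{defi}
Let $K\subset G$ be a nonempty compact set. Its potential and its contact set are
$$\varphi(W):=\max_{U\in K}\Phi(W,U),\qquad \Gamma:=\Bigl\{(W,U)\in G\times K\ |\ \varphi(W)=\Phi(W,U)\Bigr\}.$$
We write $\Gamma(W):=\{U\ |\ (W,U)\in\Gamma\}$.
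\end{defi}

The function $\varphi$ is continuous, so $\Gamma$ is compact. Countably many contact sets account for all the local maximizers.

\begin{lem}\label{count}
There are compact sets $K_l\subset G$, $l\in\mathbb{N}$, with contact sets $\Gamma_l$, such that the following holds. If $W\in G$ and $u$ is a local maximizer of $\Phi(W,E(\cdot))$ in $\U$, then $E(u)\in\Gamma_l(W)$ for some $l$.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{count}}]
Let $(\mathcal{B}_l)$ be a countable base of nonempty open sets of $\U$, and let $K_l$ be the closure of $E(\mathcal{B}_l)$. There is $l$ such that $u\in\mathcal{B}_l$ and $\Phi(W,E(v))\leq\Phi(W,E(u))$ for all $v\in\mathcal{B}_l$. By continuity, $E(u)$ maximizes $\Phi(W,\cdot)$ on $K_l$.
\end{proof}

We now fix one compact set $K$. For $(W,U)\in G\times G$ and $X\in\g$, set
$$q_{W,U}(X):=\frac{d}{dt}\Big|_{t=0}\Phi(e^{tX}W,U),\qquad Q_{W,U}(X):=\frac{d^2}{dt^2}\Big|_{t=0}\Phi(e^{tX}W,U).$$
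These are a linear form and a quadratic form on $\g$, which depend continuously on $(W,U)$. If $(W,U)\in\Gamma$, the function $\Phi(\cdot,U)$ lies below $\varphi$ and touches it at $W$. By Taylor's formula and compactness, there is $C>0$ such that, for all $(W,U)\in\Gamma$ and $|X|\leq 1$,
\begin{subequations}
\begin{gather}
\varphi(e^XW)\geq\varphi(W)+q_{W,U}(X)-C|X|^2,\label{sup1}\\
\varphi(e^XW)\geq\varphi(W)+q_{W,U}(X)+\tfrac12Q_{W,U}(X)-C|X|^3.\label{sup2}
\end{gather}
\end{subequations}

Two kinds of local maximizers have to be excluded. For the first kind, $q_{W,U}\neq0$. The control is then singular, and $q_{W,U}$ annihilates $A_1,\dots,A_m$. The next result shows that it must annihilate their brackets as well.

\begin{pro}\label{P1}
Let $X,Y\in\g$. The set of $W\in G$ for which some $U\in\Gamma(W)$ satisfies
$$q_{W,U}(X)=q_{W,U}(Y)=0\quad\text{and}\quad q_{W,U}([X,Y])\neq0$$
is a countable union of compact sets of measure zero.
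\end{pro}

For the second kind, $q_{W,U}=0$ but the Hessian has an ascent direction, which a singular control may be unable to follow.

\begin{pro}\label{P2}
The set of $W\in G$ for which some $U\in\Gamma(W)$ and some $X\in\g$ satisfy
$$q_{W,U}=0\quad\text{and}\quad Q_{W,U}(X)>0$$
is a countable union of compact sets of measure zero.
\end{pro}

Proposition \ref{P1} does not suffice by itself to exclude the first kind, because $q_{W,U}$ is not known to annihilate the drift $A_0$. In Section \ref{S4} we recover the brackets with $A_0$ one at a time, by alternating Proposition \ref{P1} with an expansion near the final time.

\section{Proof of Proposition \ref{P1}}\label{S2}

We use the volume argument of \cite{CH15,Bad19} in the following form.

\begin{lem}\label{volume}
Let $S\subset G$ be a compact set with $\vol(S)>0$, and let $g_1(t),\dots,g_r(t)\in G$ tend to $I$ as $t\rightarrow0$. For every small enough $t$, there is $W\in S$ such that $g_j(t)W\in S$ for all $j=1,\dots,r$.
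\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{volume}}]
Let $S^\delta$ be the $\delta$-neighborhood of $S$. Since $S$ is compact, we can choose $\delta>0$ with $\vol(S^\delta\setminus S)<\vol(S)/r$. For small $t$, each set $S_j:=g_j(t)^{-1}S$ is contained in $S^\delta$. It has the same volume as $S$, so
$$\vol(S\setminus S_j)=\vol(S_j\setminus S)<\vol(S)/r.$$
Hence $S\cap S_1\cap\dots\cap S_r$ is not empty.
\end{proof}

We can now prove Proposition \ref{P1}. Exchanging $X$ and $Y$ changes the sign of $[X,Y]$. So it is enough to show that, for every $\varepsilon>0$, the compact set
\begin{multline*}
S:=\Bigl\{W\in G\ |\ \exists U\in\Gamma(W):\\ q_{W,U}(X)=q_{W,U}(Y)=0,\ q_{W,U}([X,Y])\geq\varepsilon\Bigr\}
\end{multline*}
has measure zero. Suppose that it does not, and fix an integer $n$ such that
\begin{equation}\label{choice}
\frac{2C\,(|X|^2+|Y|^2)}{n}\leq\frac{\varepsilon}{2}.
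\end{equation}

For small $t>0$, let $Z_1,\dots,Z_{4n}$ be the sequence made of $n$ copies of $tX/n$, then $n$ copies of $tY/n$, then $n$ copies of $-tX/n$, and finally $n$ copies of $-tY/n$. Put $g_j(t):=e^{Z_j}\cdots e^{Z_1}$. Then
$$g_{4n}(t)^{-1}=e^{-tX}e^{-tY}e^{tX}e^{tY}=e^{Z},\qquad Z=t^2[X,Y]+O(t^3).$$
By Lemma \ref{volume}, for every small $t$ there is $W_0\in S$ such that all the points $W_j:=g_j(t)W_0$, $1\leq j\leq 4n$, belong to $S$.

We apply (\ref{sup1}) at each of the points $W_0,\dots,W_{4n}$, with the element $U$ given by the definition of $S$. Each $Z_j$ is a multiple of $X$ or of $Y$, so
$$\varphi(W_j)\geq\varphi(W_{j-1})-C|Z_j|^2,\qquad 1\leq j\leq4n.$$
Since $W_0=e^ZW_{4n}$ and the forms $q_{W,U}$ are uniformly bounded, we also have
$$\varphi(W_0)\geq\varphi(W_{4n})+\varepsilon t^2-O(t^3).$$
Adding these inequalities and using (\ref{choice}), we get
$$0\geq\varepsilon t^2-\frac{2C\,(|X|^2+|Y|^2)}{n}\,t^2-O(t^3)\geq\frac{\varepsilon}{2}\,t^2-O(t^3).$$
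This is false for small $t$, and Proposition \ref{P1} is proved.

\begin{rmk}
Proposition \ref{P1} is a Frobenius property for the semiconvex function $\varphi$. It is related to the smallness of the characteristic sets of $C^{1,1}$ hypersurfaces \cite{Bal03}, and both propositions could also be obtained from Alexandrov's theorem.
\end{rmk}

\section{Proof of Proposition \ref{P2}}\label{S3}

The set under consideration is the union of the compact sets
$$S:=\Bigl\{W\in G\ |\ \exists U\in\Gamma(W):\ q_{W,U}=0,\ Q_{W,U}(X)\geq1/k\Bigr\},$$
where $k\geq1$ is an integer and $X$ runs over a countable dense subset of $\g$. Fix $k$ and $X$. By (\ref{sup2}), there is $t_0>0$ such that
\begin{equation}\label{strict}
\varphi(e^{tX}W)>\varphi(W),\qquad\forall W\in S,\quad 0<|t|\leq t_0.
\end{equation}
If $\vol(S)>0$, Lemma \ref{volume} gives $t\in(0,t_0]$ and $W\in S$ such that $W':=e^{tX}W\in S$. Applying (\ref{strict}) to $(W,t)$ and to $(W',-t)$, we obtain $\varphi(W')>\varphi(W)>\varphi(W')$. Therefore $\vol(S)=0$.

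\section{End of the proof of Theorem \ref{T1}}\label{S4}

Let $u$ be a control, $U(\cdot)$ its trajectory and $A(t):=A_0+\sum_iu_i(t)A_i$. Given a linear form $p$ on $\g$, we set
$$h_X(t):=p\Bigl(U(T)U(t)^{-1}\,X\,U(t)U(T)^{-1}\Bigr),\qquad X\in\g.$$
These functions are absolutely continuous, and by (\ref{ODE}),
\begin{equation}\label{adj}
\dot h_X(t)=h_{[X,A(t)]}(t)\quad\text{a.e.},\qquad h_X(T)=p(X).
\end{equation}

\begin{lem}\label{first}
Let $u$ be a local maximizer of $\Phi(W,E(\cdot))$ in $\U$, and let
\begin{equation}\label{defp}
p(X):=\frac{d}{ds}\Big|_{s=0}\Phi\bigl(W,e^{sX}E(u)\bigr).
\end{equation}
Then
\begin{equation}\label{sing}
h_{A_i}(t)=0,\qquad\forall t\in[0,T],\quad\forall i=1,\dots,m.
\end{equation}
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{first}}]
By variation of constants,
$$D_uE(v)=U(T)\int_0^T\sum_{i=1}^mv_i(t)\,U(t)^{-1}A_iU(t)\,dt.$$
So the derivative of $\Phi(W,E(\cdot))$ at $u$ in the direction $v$ is $\int_0^T\sum_iv_ih_{A_i}\,dt$. It vanishes for every $v\in\U$. As $\U$ is dense in $L^1$ and the $h_{A_i}$ are continuous, (\ref{sing}) follows.
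\end{proof}

For $k\geq0$, let $\mathcal{L}_k$ be the smallest subset of $\g$ which is closed under brackets and contains
$$(\ad A_0)^jA_i,\qquad0\leq j\leq k,\quad1\leq i\leq m.$$
It is a countable set, and its linear span $\mathfrak{a}_k$ is a Lie subalgebra. We put $\mathfrak{a}_{-1}:=\{0\}$. Since $\ad A_0$ is a derivation,
\begin{equation}\label{filt}
[A_0,\mathfrak{a}_k]\subset\mathfrak{a}_{k+1},\qquad[A_i,\mathfrak{a}_k]\subset\mathfrak{a}_k\quad(1\leq i\leq m).
\end{equation}
The union $\mathfrak{a}$ of the $\mathfrak{a}_k$ is the zero-time ideal of Sussmann and Jurdjevic \cite{SJ72}. If the system is controllable, then $\mathfrak{a}$ is an ideal of $\g$ by (\ref{filt}). The quotient $\g/\mathfrak{a}$ is generated by the class of $A_0$, hence abelian. As $[\g,\g]=\g$, we get
\begin{equation}\label{full}
\bigcup_{k\geq0}\mathfrak{a}_k=\g.
\end{equation}

The next lemma requires no regularity of the control.

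\begin{lem}\label{flat}
Let $u\in L^1([0,T],\R^m)$ and let $p$ be a linear form satisfying (\ref{sing}). If $k\geq0$ and $p$ vanishes on $\mathfrak{a}_{k-1}$, then $p\bigl((\ad A_0)^kA_i\bigr)=0$ for $i=1,\dots,m$.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{flat}}]
Set $w_0:=1$, $w_j(s):=u_j(T-s)$ for $j\geq1$, and
$$\eta(t):=\int_0^t\sum_{j=1}^m|w_j(s)|\,ds,$$
which tends to $0$ with $t$. Iterating (\ref{adj}) gives the absolutely convergent series
$$h_{A_i}(T-t)=\sum_{r\geq0}\ \sum_{j_1,\dots,j_r=0}^mp\bigl(\ad A_{j_r}\cdots\ad A_{j_1}A_i\bigr)\,I_{j_1\dots j_r}(t),$$
where
$$I_{j_1\dots j_r}(t):=\int_{t>s_1>\dots>s_r>0}w_{j_1}(s_1)\cdots w_{j_r}(s_r)\,ds.$$
Say that a word $j_1\dots j_r$ has type $(a,b)$ if it has $a$ letters equal to $0$ and $b$ other letters. The sum of the $|I_{j_1\dots j_r}(t)|$ over the words of type $(a,b)$ is at most $t^a\eta(t)^b/(a!\,b!)$.

By (\ref{filt}), the bracket attached to a word of type $(a,b)$ lies in $\mathfrak{a}_a$. So the words with $a<k$ contribute nothing. The only word of type $(k,0)$ contributes $p\bigl((\ad A_0)^kA_i\bigr)t^k/k!$. For some constant $c$, the contribution of all the other words is bounded by
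$$c\sum_{\substack{a\geq k,\ b\geq0\\(a,b)\neq(k,0)}}\frac{(ct)^a\,(c\eta(t))^b}{a!\,b!}=O\bigl(t^k(t+\eta(t))\bigr)=o(t^k).$$
Since $h_{A_i}\equiv0$, we conclude by dividing by $t^k$ and letting $t\rightarrow0$.
\end{proof}

We now prove Theorem \ref{T1}. Take $\Phi(W,U)=F(W^{-1}U)$. Let $\mathcal{Z}$ be the union of the sets given by Propositions \ref{P1} and \ref{P2}, for all the compact sets $K_l$ of Lemma \ref{count} and all $X,Y\in\bigcup_k\mathcal{L}_k$. It is a countable union of compact sets of measure zero.

Let $W\notin\mathcal{Z}$, let $u$ be a local maximizer of $J_W$, and put $U=E(u)$. By Lemma \ref{count}, $U\in\Gamma_l(W)$ for some $l$. The form $p$ defined by (\ref{defp}) satisfies (\ref{sing}). Moreover $q_{W,U}=-p$, because $\Phi(e^{tX}W,U)=\Phi(W,e^{-tX}U)$.

We claim that $p$ vanishes on $\mathfrak{a}_k$ for every $k\geq-1$. This is clear for $k=-1$. If $p$ vanishes on $\mathfrak{a}_{k-1}$, then by Lemma \ref{flat} it vanishes on all the generators of $\mathcal{L}_k$. Since $W\notin\mathcal{Z}$, the set $\mathcal{L}_k\cap\ker p$ is closed under brackets. It is therefore equal to $\mathcal{L}_k$, which proves the claim.

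By (\ref{full}), $q_{W,U}=0$. Using again $W\notin\mathcal{Z}$, we get $Q_{W,U}\leq0$. Finally, with $V=W^{-1}U$,
$$\Phi(e^{tX}W,U)=F\bigl(e^{-tW^{-1}XW}V\bigr),\qquad\forall X\in\g.$$
So $V$ is a critical point of $F$ with negative semidefinite Hessian. Together with Lemma \ref{kin}, this proves Theorem \ref{T1}.

\begin{rmk}
The first assertion of Theorem \ref{T1} holds, with the same proof, on every compact connected semisimple Lie group. This covers, for instance, the simultaneous control of several systems by the same field.
\end{rmk}

\section{Proof of Theorem \ref{T2}}\label{S5}

For a system $A=(A_0,\dots,A_m)$, write $E^A$ for its End-point mapping and $J^A(u):=|\psi_1^*E^A(u)\psi_0|^2$. For $U\in G$, set
$$M(U):=\bigl[U\psi_0\psi_0^*U^*,\ \psi_1\psi_1^*\bigr]\in\g.$$
Then
\begin{equation}\label{pM}
\frac{d}{ds}\Big|_{s=0}|\psi_1^*e^{sX}U\psi_0|^2=\tr\bigl(XM(U)\bigr),\qquad\forall X\in\g.
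\end{equation}

\begin{lem}\label{comm}
For almost every $A\in\g^{m+1}$ and every local maximizer $u$ of $J^A$, the matrix $U=E^A(u)$ commutes with $M(U)$.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{comm}}]
Let $\mathcal{N}$ be the set of systems for which the conclusion fails. For each $l$, consider the pairs $(A,u)\in\g^{m+1}\times\mathcal{B}_l$ such that $u$ maximizes $J^A$ on $\mathcal{B}_l$ and $E^A(u)$ does not commute with $M(E^A(u))$. They form a Borel set, and $\mathcal{N}$ is the union of the projections of these sets. So $\mathcal{N}$ is a Suslin set, hence Lebesgue measurable (see \cite{Kec95}). The Lebesgue measure of $\g^{m+1}$ is invariant under simultaneous conjugation. By Fubini's theorem, it is enough to prove that, for every controllable $A$, we have $W^{-1}AW\notin\mathcal{N}$ for almost every $W\in G$.

Fix such a system $A$, and take
$$\Phi(W,U):=|\psi_1^*W^{-1}UW\psi_0|^2.$$
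Since $E^{W^{-1}AW}=W^{-1}E^AW$, we have $J^{W^{-1}AW}=\Phi(W,E^A(\cdot))$. Let $W$ lie outside the null sets of Proposition \ref{P1}, for all the $K_l$ and all $X,Y$ among $A_0,\dots,A_m$ and their iterated brackets. Let $u$ be a local maximizer of $\Phi(W,E^A(\cdot))$, let $U=E^A(u)$, and define $p$ by (\ref{defp}). From $\Phi(e^{tX}W,U)=\Phi(W,e^{-tX}Ue^{tX})$, we obtain
$$q_{W,U}(X)=p(UXU^{-1})-p(X)=h_X(0)-h_X(T).$$
By (\ref{sing}), this vanishes for $X=A_1,\dots,A_m$. It also vanishes for $X=A_0$. Indeed, $[A_0,A(t)]=-\sum_iu_i(t)[A_i,A(t)]$, so (\ref{adj}) gives $\dot h_{A_0}=-\sum_iu_i\dot h_{A_i}=0$.

By Lemma \ref{count}, the choice of $W$ and controllability, it follows that $q_{W,U}=0$. Thus $p$ is invariant under conjugation by $U$. By (\ref{pM}), this means that $W^{-1}UW$ commutes with $M(W^{-1}UW)$. Hence $W^{-1}AW\notin\mathcal{N}$.
\end{proof}

Let $(e_1,e_2)$ be an orthonormal basis of $\mathrm{Span}\{\psi_0,\psi_1\}$ with $e_1=\psi_1$, and write $X_{12}:=e_1^*Xe_2$. Set $Y:=[A_1,A_0]$ if $m=1$ and $Y:=A_2$ if $m\geq2$. The polynomial
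$$D(A):=\mathrm{Im}\Bigl((A_1)_{12}\,\overline{Y_{12}}\Bigr)$$
is not identically zero. For instance, if $A_0=\mathrm{i}(e_1e_1^*-e_2e_2^*)$, $A_1=e_1e_2^*-e_2e_1^*$ and, when $m\geq2$, $A_2=[A_1,A_0]$, then $(A_1)_{12}=1$ and $Y_{12}=-2\mathrm{i}$. The analytic function $A_0\mapsto\psi_1^*e^{TA_0}\psi_0$ is not identically zero either, since $\exp:\g\rightarrow G$ is onto. So almost every $A$ satisfies
$$A\notin\mathcal{N},\qquad D(A)\neq0,\qquad\psi_1^*e^{TA_0}\psi_0\neq0.$$
Fix such a system and a local maximizer $u$ of $J^A$, and put $U=E^A(u)$.

Suppose that $J^A(u)=0$. Then $J^A$ vanishes near $u$. The analytic function $s\mapsto J^A(su)$ vanishes near $s=1$, hence at $s=0$. This contradicts $\psi_1^*e^{TA_0}\psi_0\neq0$.

Suppose that $0<J^A(u)<1$. Then $U\psi_0=\alpha e_1+\beta f$, where $f$ is a unit vector orthogonal to $e_1$ and $\alpha\beta\neq0$. We compute
$$M(U)=\bar\alpha\beta\,fe_1^*-\alpha\bar\beta\,e_1f^*.$$
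The range of $M(U)$ is the plane $\mathrm{Span}\{e_1,f\}$, which contains $U\psi_0$. It is invariant under $U^{-1}$, because $U$ commutes with $M(U)$. So it contains $\psi_0$, and $f$ is a multiple of $e_2$. Therefore $M(U)=z\,e_2e_1^*-\bar z\,e_1e_2^*$ with $z\neq0$, and the form (\ref{pM}) is
$$p(X)=2\,\mathrm{Re}(zX_{12}).$$
By Lemma \ref{first}, $p(A_1)=0$, and $p(Y)=0$ if $m\geq2$. If $m=1$, then $h_Y=\dot h_{A_1}=0$ by (\ref{adj}), so again $p(Y)=0$. The numbers $(A_1)_{12}$ and $Y_{12}$ thus lie on the same real line through $0$, which contradicts $D(A)\neq0$.

We conclude that $J^A(u)=1$.

\section{Proof of Theorem \ref{T3}}\label{S6}

After rescaling time, we may assume that $T=1$. We write $A_j=-\mathrm{i}H_j$, so that $9J_I(u)=|\tr U(1)|^2$. On the constant controls $y\in\R$, this quantity is
$$j(y):=\bigl|\tr e^{-\mathrm{i}(H_0+yH_1)}\bigr|^2.$$
The set $\mathcal{O}$ will be a neighborhood of the system
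$$\bar H_0=\begin{pmatrix}-a&0&0\\0&0&0\\0&0&a\end{pmatrix},\qquad\bar H_1=\begin{pmatrix}1&\varepsilon&0\\\varepsilon&-2&\varepsilon\\0&\varepsilon&1\end{pmatrix},\qquad a=\frac{5\pi}{3}.$$
Exchanging the first and third basis vectors changes the sign of $\bar H_0$ and fixes $\bar H_1$. So for this system $j$ is even, and $j(0)=4$. When $\varepsilon=0$ we have $j(y)=2+2\cos3y$. We fix $\varepsilon>0$ so small that $j''(0)<0$. Then, for every system close to $(\bar H_0,\bar H_1)$, the function $j$ has a local maximizer $y_*$ close to $0$, with $j(y_*)<9/2$.

To compare with nonconstant controls, we use Goh's transformation \cite{Goh66}. Given $u\in L^1$, let $y:=\int_0^1u$, and let $x$ be the primitive of $u-y$ with zero mean. Note that $x(0)=x(1)$ and $\|x\|_\infty\leq\|u-y\|_{L^1}$.

\begin{lem}\label{goh}
If $(H_0,H_1,y)$ is close enough to $(\bar H_0,\bar H_1,0)$ and $\|x\|_\infty$ is small enough, then $|\tr U(1)|^2\leq j(y)$.
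\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{goh}}]
Put $H:=H_0+yH_1$ and $V(t):=e^{\mathrm{i}x(t)H_1}U(t)e^{-\mathrm{i}x(0)H_1}$. Then $V(0)=I$, $\tr V(1)=\tr U(1)$, and
$$\dot V=-\mathrm{i}\,e^{\mathrm{i}xH_1}He^{-\mathrm{i}xH_1}V=-\mathrm{i}\bigl(H+xB_1+x^2B_2+O(|x|^3)\bigr)V,$$
where $B_1=\mathrm{i}[H_1,H]$ and $B_2=-\frac12[H_1,[H_1,H]]$. Let $z:=\tr e^{-\mathrm{i}H}$. Since $\tr(e^{-\mathrm{i}H}B_1)=0$, the Dyson series gives
$$\tr V(1)=z+R(x)+O\bigl(\|x\|_\infty\|x\|_{L^2}^2\bigr),$$
uniformly for bounded $H$ and $H_1$, with
$$R(x):=-\mathrm{i}\tr(e^{-\mathrm{i}H}B_2)\,\|x\|_{L^2}^2-\int_0^1\!\!\int_0^t\kappa(t-s)\,x(t)x(s)\,ds\,dt,$$
$$\kappa(\tau):=\tr\bigl(e^{-\mathrm{i}(1-\tau)H}B_1e^{-\mathrm{i}\tau H}B_1\bigr).$$
Consequently,
\begin{equation}\label{exp}
|\tr U(1)|^2=j(y)+2\,\mathrm{Re}\bigl(\bar zR(x)\bigr)+O\bigl(\|x\|_\infty\|x\|_{L^2}^2\bigr).
\end{equation}

Let us compute at $(H,H_1)=(\bar H_0,\bar H_1)$. There $z=2$. The nonzero entries of the Hermitian matrix $B_1$ are the four entries next to the diagonal, and they have modulus $\varepsilon a$. The diagonal of $B_2$ is $(\varepsilon^2a,0,-\varepsilon^2a)$. Hence
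$$-\mathrm{i}\tr(e^{-\mathrm{i}H}B_2)=2\varepsilon^2a\sin a,\qquad\kappa(\tau)=2\varepsilon^2a^2\bigl(\cos a\tau+\cos a(1-\tau)\bigr).$$
The $1$-periodic extension of $\kappa$ is even, with Fourier coefficients
$$\hat\kappa_n=\frac{4\varepsilon^2a^3\sin a}{a^2-4\pi^2n^2}.$$
So the double integral in $R$ equals $\frac12\sum_n\hat\kappa_n|\hat x_n|^2$. Since $\hat x_0=0$, $a<2\pi$ and $\sin a<0$, we obtain
$$R(x)=2\varepsilon^2a\sin a\sum_{n\neq0}\frac{4\pi^2n^2}{4\pi^2n^2-a^2}\,|\hat x_n|^2\leq-2\varepsilon^2a|\sin a|\,\|x\|_{L^2}^2.$$

The quadratic form $\mathrm{Re}(\bar zR)$ on $L^2$ depends continuously, in norm, on $(H,H_1)$. It therefore stays uniformly negative definite on the functions with zero mean when $(H,H_1)$ is close to $(\bar H_0,\bar H_1)$. The lemma follows from (\ref{exp}).
\end{proof}

Let $\mathcal{O}$ be a small neighborhood of $(-\mathrm{i}\bar H_0,-\mathrm{i}\bar H_1)$. For a system in $\mathcal{O}$ and a control $u$ close to the constant $y_*$ in $L^1$, Lemma \ref{goh} gives
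$$9J_I(u)\leq j(y)\leq j(y_*)=9J_I(y_*).$$
Thus $y_*$ is a local maximizer of $J_I$ in $\U$, and $J_I(y_*)<1/2$.

It remains to compute $\sup J_I$. For almost every $H_1$, two eigenvalues $\lambda_1,\lambda_2$ of $H_1$ are rationally independent. Then $\lambda_1$, $\lambda_2$ and $\lambda_3=-\lambda_1-\lambda_2$ are distinct. As $y\rightarrow+\infty$, the eigenvalues of $H_0+yH_1$ are $y\lambda_k+c_k+O(1/y)$, where $c_1+c_2+c_3=0$. By Kronecker's theorem, there is a sequence $y\rightarrow+\infty$ along which all three tend to $0$ modulo $2\pi$. Along this sequence $J_I(y)\rightarrow1$, and Theorem \ref{T3} is proved.

\appendix

\section{Proof of Lemma \ref{kin}}\label{A}

Let $V\in G$ be such that, for every $X\in\g$, the function $f_X(t):=F(e^{tX}V)$ satisfies $f_X'(0)=0$ and $f_X''(0)\leq0$.\\

Consider first (\ref{gate}), and drop the factor $1/N^2$. If $\tr V=0$, then $f_X''(0)=2|\tr(XV)|^2$, so $\tr(XV)=0$ for all $X\in\g$. This forces the unitary matrix $V$ to be scalar, which is incompatible with $\tr V=0$. Hence some multiple $V'=e^{\mathrm{i}\theta}V$ has positive trace, and
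$$f_X'(0)=(\tr V')\,\tr\bigl(X(V'-V'^*)\bigr).$$
Since $V'-V'^*\in\g$, the matrix $V'$ is Hermitian, with eigenvalues $\pm1$. Let $P$ be the projector onto the eigenspace of $-1$. Its rank $k$ is less than $N/2$. For $X=\mathrm{i}(P-\frac kNI)$ we have $f_X(t)=|N-k-ke^{\mathrm{i}t}|^2$, so $f_X''(0)=2k(N-k)$. Therefore $k=0$, and $V$ is scalar. It is then a global maximizer.\\

Consider now (\ref{obs}), and put $\sigma:=V\rho V^*$. We have $f_X'(0)=\tr(X[\sigma,O])$ with $[\sigma,O]\in\g$, so $\sigma$ and $O$ commute. Let $(e_j)$ be a common orthonormal eigenbasis, with eigenvalues $\sigma_j$ and $o_j$. For $X=e_je_k^*-e_ke_j^*$,
$$f_X(t)=F(V)-(\sigma_j-\sigma_k)(o_j-o_k)\sin^2t.$$
Thus $(\sigma_j-\sigma_k)(o_j-o_k)\geq0$ for all $j,k$. It follows that $F(V)$ is the sum of the products of the eigenvalues of $\rho$ and $O$, both arranged in decreasing order. This value is the same for all the points $V$ under consideration, and these include the global maximizers of $F$. So $F(V)=\max_GF$.
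\begin{flushright}$\square$\end{flushright}

\begin{thebibliography}{99}

\bibitem{Alt02} C. Altafini. Controllability of quantum mechanical systems by root space decomposition of $\mathfrak{su}(N)$. \emph{J. Math. Phys.} 43 (2002), 2051--2062.

\bibitem{Bad19} Z. Badreddine. Mass transportation on sub-Riemannian structures of rank two in dimension four. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019), 837--860.

\bibitem{Bal03} Z. M. Balogh. Size of characteristic sets and functions with prescribed gradient. \emph{J. Reine Angew. Math.} 564 (2003), 63--83.

\bibitem{Bro91} R. W. Brockett. Dynamical systems that sort lists, diagonalize matrices, and solve linear programming problems. \emph{Linear Algebra Appl.} 146 (1991), 79--91.

\bibitem{CH15} F. Cavalletti and M. Huesmann. Existence and uniqueness of optimal transport maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015), 1367--1377.

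\bibitem{CR07} R. Chakrabarti and H. Rabitz. Quantum control landscapes. \emph{Int. Rev. Phys. Chem.} 26 (2007), 671--735.

\bibitem{FS13} P. de Fouquieres and S. G. Schirmer. A closer look at quantum control landscapes and their implication for control optimization. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 16 (2013), 1350021.

\bibitem{Goh66} B. S. Goh. Necessary conditions for singular extremals involving multiple control variables. \emph{SIAM J. Control} 4 (1966), 716--731.

\bibitem{Kec95} A. S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{LRT26} A. Lerario, L. Rizzi and D. Tiberio. A sub-Riemannian endpoint map with no regular values. Preprint, arXiv:2609.05991, 2026.

\bibitem{PI12} A. Pechen and N. Il'in. Trap-free manipulation in the Landau--Zener system. \emph{Phys. Rev. A} 86 (2012), 052117.

\bibitem{PI14} A. N. Pechen and N. B. Il'in. Coherent control of a qubit is trap-free. \emph{Proc. Steklov Inst. Math.} 285 (2014), 233--240.

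\bibitem{PT11} A. N. Pechen and D. J. Tannor. Are there traps in quantum control landscapes? \emph{Phys. Rev. Lett.} 106 (2011), 120402.

\bibitem{RHR04} H. Rabitz, M. Hsieh and C. Rosenthal. Quantum optimally controlled transition landscapes. \emph{Science} 303 (2004), 1998--2001.

\bibitem{RRW17} B. Russell, H. Rabitz and R.-B. Wu. Control landscapes are almost always trap free: a geometric assessment. \emph{J. Phys. A} 50 (2017), 205302.

\bibitem{SJ72} H. J. Sussmann and V. Jurdjevic. Controllability of nonlinear systems. \emph{J. Differential Equations} 12 (1972), 95--116.

\bibitem{Vil08} C. Villani. \emph{Optimal Transport, Old and New}. Springer, 2009.

\bibitem{WZ26} B. Wang and I. Zelenko. An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps. Preprint, arXiv:2610.24080, 2026.

\bibitem{WLDHR12} R.-B. Wu, R. Long, J. Dominy, T.-S. Ho and H. Rabitz. Singularities of quantum control landscapes. \emph{Phys. Rev. A} 86 (2012), 013405.

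\bibitem{Zhd18} D. V. Zhdanov. Comment on ``Control landscapes are almost always trap free: a geometric assessment''. \emph{J. Phys. A} 51 (2018), 508001.

\end{thebibliography}

\end{document}
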